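\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z_0}
\newcommand{\tB}{\widetilde B}
\newcommand{\sg}{\mathsf g}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A sharp condition on the noise]{Mixing of 2D Navier-Stokes equations with time-dependent forcing: a sharp condition on the degenerate noise}
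\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D Navier-Stokes equations on the torus with a bounded time-dependent force and a white noise acting on a finite symmetric set of Fourier modes. We prove that the system is exponentially mixing for all viscosities and all forces if and only if the forced modes generate $\Z^2$ and do not lie on one circle of radius greater than one. This includes noise on the four lowest modes, for which the bracket condition of Hairer and Mattingly fails. The force need not be recurrent in time. We also obtain a strong law of large numbers and a Berry-Esseen bound. For noise on a larger circle we construct periodic forces with several periodic invariant measures. For noise on one pair of modes $\pm k$ with $|k|>1$, the unforced equation has several stationary measures at small viscosity.
\end{abstract}
\maketitle
\tableofcontents

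\section{Introduction}
We ask which degenerate noises make the Navier-Stokes equations on $\mathbb T^2=\R^2/2\pi\Z^2$ mixing, whatever the viscosity and the deterministic force. In vorticity form the equations are
\begin{equation}\label{NS}
dw=\big(\nu\Delta w+\tfrac12\tB(w,w)+f(t)\big)dt+G\,dW,\qquad w(s)=w_0,
\end{equation}
where $\tB(u,w)=-\mathcal Ku\cdot\nabla w-\mathcal Kw\cdot\nabla u$ and $\mathcal K$ is the Biot-Savart operator. The phase space $H$ consists of the real mean zero functions in $L^2(\mathbb T^2)$, with the normalized Lebesgue measure. The Sobolev space $H_r$ has norm $\|w\|_r=\|(-\Delta)^{r/2}w\|$. The force belongs to $L^\infty(\R;H)$. The noise is $GW=\sum_{i=1}^dg_iW_i$, with independent Brownian motions $W_i$ and linearly independent smooth $g_i\in H$.

Put $E=\mathrm{span}\{g_i\}$. We call the noise \emph{homogeneous} if
\[E=\mathrm{span}\{\cos k\cdot x,\ \sin k\cdot x:\ k\in\cZ\}\]
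for a finite nonempty set $\cZ=-\cZ\subset\Z^2\setminus\{0\}$. Let $A_1=\{g_i\}$ and $A_{n+1}=A_n\cup\{\tB(h,g_i):h\in A_n,\ i\le d\}$, and let $A_\infty$ be the closed span of these sets.

Denote the transition operators of \eqref{NS} by $\cP_{s,t}$. An \emph{invariant measure} is a family $\{\mu_t\}_{t\in\R}$ in the space $\cP(H)$ of probability measures with $\cP_{s,t}^*\mu_s=\mu_t$. For $\eta>0$ let $V(w)=e^{\eta\|w\|^2}$ and
\[\rho(u,u')=\inf\int_0^1V(\gamma(r))\|\dot\gamma(r)\|\,dr,\]
the infimum being over paths from $u$ to $u'$. We use $\rho$ also for the associated Wasserstein distance. Following \cite{HM08} and \cite[Theorem 2.2]{LL21}, we say that \eqref{NS} is \textbf{exponentially mixing} if for every small $\eta$ there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
\rho(\cP_{s,t}^*\mu,\cP_{s,t}^*\mu')\le Ce^{-\gamma(t-s)}\rho(\mu,\mu'),\qquad s\le t,\quad\mu,\mu'\in\cP(H).
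\end{equation}

\medskip\noindent\textbf{Main Theorem.} {\it Let the noise be homogeneous.
\begin{enumerate}
\item Suppose that $\cZ$ generates $\Z^2$ and is not contained in a circle $\{|k|^2=N\}$ with $N>1$. Then \eqref{NS} is exponentially mixing for every $\nu>0$ and every $f\in L^\infty(\R;H)$. It has a unique invariant measure that is bounded in probability, and this measure is periodic if $f$ is. The strong law of large numbers and the central limit theorem hold in continuous time, the latter at rate $t^{-1/2}$ when the variance grows linearly.
\item For every other $\cZ$, exponential mixing fails for some $\nu$ and some smooth time-periodic $f$. More precisely:
\begin{enumerate}
\item[(i)] If $\cZ\subset\{|k|^2=N\}$ with $N>1$, then for every $\nu>0$ there is such an $f$ with at least two periodic invariant measures. If moreover $\cZ=\{\pm k\}$, then for $f=0$ and all small $\nu$ there are at least two stationary measures.
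\item[(ii)] If $\cZ$ does not generate $\Z^2$, then for every large $\nu$ there is such an $f$ for which \eqref{mix} fails.
\end{enumerate}
\end{enumerate}}
\medskip

Hairer and Mattingly \cite{HM06,HM08} proved unique ergodicity and exponential mixing in the autonomous case when $\cZ$ generates $\Z^2$ and contains two vectors of different lengths. These conditions give $A_\infty=H$. Periodic forces with nondegenerate noise were treated by Da Prato and Debussche \cite{DD08}. Liu and Lu \cite{LL21} treated periodic forces under the condition $A_\infty=H$ and a bound on the Grashof number. In \cite{LL22} they removed that bound and allowed quasi-periodic $f\in C_b(\R;H_2)$, still under a bracket condition. For Diophantine frequencies they also obtained a central limit theorem, at a rate slower than $t^{-1/4}$.

The Main Theorem replaces the bracket condition by one that is necessary and sufficient. The new positive case is the first shell $\cZ=\{\pm(1,0),\pm(0,1)\}$, where $A_\infty=E$ has dimension four. If $f$ also takes values in $E$, then $E$ attracts every solution; see \cite{Mar86} and \cite[Remark 3.4]{HS26}. For general $f$ there is no such reduction, and the noise has to control the unstable directions through brackets that depend on the solution.

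In the opposite direction, Hairer and Mattingly conjectured in \cite[Remark 2.4]{HM06} that degenerate choices of $\cZ$ give several stationary measures when $f=0$ and $\nu$ is small. Hairer and Stacy \cite{HS26} proved this for Galerkin truncations with $\cZ=\{|k|=5\}$, and left the full equation open. Part (2)(i) proves the conjecture for the full equation when $\cZ=\{\pm k\}$ and $|k|>1$. We know of no earlier case of it in infinite dimensions.

Some questions are not settled here. In (2)(ii) we disprove \eqref{mix} but not uniqueness, and only for large $\nu$. We do not prove the conjecture with $f=0$ for other sets $\cZ$. For inhomogeneous noise we give only a sufficient condition, hypothesis (H1) below. It restricts the $g_i$ more than the hypotheses stated in \cite{LL21,LL22}.

The proof of part (1) follows the scheme of \cite{HM08}: a Lyapunov function, a gradient inequality and irreducibility. We derive the gradient inequality by compactness from an almost sure statement about the kernel of the Malliavin matrix. That qualitative information of this kind can suffice was shown for bounded noise in \cite{KNS20}. As in \cite{MP06}, we analyze the kernel through quadratic variations. On the first shell this leads to a Lie algebra of matrices, which we compute with the diagonal commutators used by Bedrossian and Punshon-Smith \cite{BP24} for Galerkin truncations. Irreducibility under the bracket condition is the Agrachev-Sarychev argument \cite{AS06}, in the scaling form of \cite{GHM18}. On the first shell we instead use the noise to send the vorticity to high frequencies.

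Part (2) rests on the enstrophy minus $N$ times the energy. Its differential inequality is known for deterministic forcing at one scale \cite{CFM94,TS02}. Noise on the circle $|k|^2=N$ does not change this quantity, so the cone where it is negative is invariant. Inside the cone, a transfer of vorticity to high frequencies drives the solution away from the forced modes. We therefore need no regularity estimate for the projective process, which is the obstacle noted in \cite{HS26}.

\section{Preliminaries and main results}
Let $e_k=e^{ik\cdot x}$, let $u_k$ be the Fourier coefficients of $u$, and put $l\times j=l_1j_2-l_2j_1$. We write $B_R$ for the closed ball of radius $R$ in $H$, and $\mathcal F_M$ for the forces with $\|f\|_{L^\infty(\R;H)}\le M$. Since $\mathcal F_M$ is invariant under time shifts, we often take $s=0$. The solution is denoted by $w_t$, and $J_{r,t}$ is the solution operator of $\dot\xi=\nu\Delta\xi+\tB(w,\xi)$.

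Both $\tB(a,b)=-\mathrm{div}(b\mathcal Ka+a\mathcal Kb)$ and $\tB(a,b)=-\mathrm{curl\,div}(\mathcal Ka\otimes\mathcal Kb+\mathcal Kb\otimes\mathcal Ka)$ hold. With the Sobolev embeddings they give
\begin{equation}\label{bil}
\begin{gathered}
\|\tB(a,b)\|\le C\|a\|_1\|b\|_1,\qquad\|\tB(a,b)\|_{-1}\le C\|a\|_{1/2}\|b\|,\\
\|\tB(a,b)\|_{-2}\le C\min\{\|a\|\|b\|,\ \|a\|_1\|b\|_{-1}\}.
\end{gathered}
\end{equation}

\subsection{Shells}
Fix $N=|k|^2$ for some $k\ne0$. Let $E_N$ be the eigenspace of $-\Delta$ for the eigenvalue $N$, and let $\Pi$ be the projection onto $E_N^\perp$. Put
\[\alpha_l=1-N/|l|^2,\qquad S=1+N\Delta^{-1},\qquad q(u)=\ip{Su}{u}=\sum_l\alpha_l|u_l|^2.\]
A mode $l$ is \emph{low} if $0<|l|^2<N$. For $|j|^2=N$ we have
\begin{equation}\label{Bjk}
\tB(e_j,e_l)=N^{-1}(l\times j)\,\alpha_l\,e_{l+j},
\end{equation}
so $\tB$ vanishes on $E_N\times E_N$. Conservation of energy and enstrophy gives $\ip{Sw}{\tB(w,w)}=0$. Polarizing, we get
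\begin{equation}\label{polar}
\ip{S\xi}{\tB(w,w)}+2\ip{Sw}{\tB(w,\xi)}=0.
\end{equation}
For $z\in E_N$ define $L_z=\Pi\tB(z,\cdot)$ on $E_N^\perp$. By \eqref{polar}, the flow of $L_z$ conserves $q$.

For $|k|^2=N$ let $E(k)=\mathrm{span}\{\cos k\cdot x,\sin k\cdot x\}$, and let $\cG_k$ be the group generated by the operators $e^{L_z}$, $z\in E(k)$. It acts separately on the modes of each line $l+\Z k$. Write $u_n=u_{l+nk}$, $\alpha_n=\alpha_{l+nk}$ and $z=ae_k+\bar ae_{-k}$. Whenever $\alpha_n\ne0$,
\begin{equation}\label{line}
(L_zu)_n=c\,(a\,\alpha_{n-1}u_{n-1}-\bar a\,\alpha_{n+1}u_{n+1}),\qquad c=(l\times k)/N.
\end{equation}
Thus $L_z$ is bounded on each line and vanishes on the modes parallel to $k$. Each element of $\cG_k$ is the time one map of $u'=L_{Z(r)}u$ for some smooth compactly supported $Z:(0,1)\to E(k)$. Indeed, one applies its factors in succession.

\subsection{Main results}
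The positive results hold under either of the following hypotheses.
\begin{enumerate}
\item[(H1)] $A_\infty=H$, and $E$ is spanned by functions $g$ with $\tB(g,g)=0$.
\item[(H2)] $E=E_1$.
\end{enumerate}
Let $\mathcal B_0=\sum\|g_i\|^2$ and fix $0<\eta\le\nu/(16\mathcal B_0)$. For $\phi\in C^1(H)$ put
\[[\phi]=\sup\|\nabla\phi\|/V,\qquad\|\phi\|_\eta=\sup|\phi|/V+[\phi].\]
Let $C^1_\eta$ be the space where $\|\phi\|_\eta<\infty$. In the next two theorems the constants depend only on $\nu,G,M,\eta$.

\begin{theorem}[Ergodicity and mixing]\label{T1}
Assume (H1) or (H2), and let $f\in\mathcal F_M$. There is a unique invariant measure with $\lim_{R\to\infty}\sup_t\mu_t(B_R^c)=0$. It satisfies $\sup_t\mu_t(V^4)\le C$ and
\begin{equation}\label{obs}
\|\cP_{s,t}\phi-\mu_t(\phi)\|_\eta\le Ce^{-\gamma(t-s)}\|\phi\|_\eta,\qquad\phi\in C^1_\eta.
\end{equation}
If $f$ is $\tau$-periodic, then $\mu_t$ is the only $\tau$-periodic invariant measure.
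\end{theorem}

\begin{theorem}[Contraction on $\cP(H)$]\label{T2}
Assume (H1) or (H2), and let $f\in\mathcal F_M$. Then $[\cP_{s,t}\phi]\le Ce^{-\gamma(t-s)}[\phi]$ whenever $[\phi]<\infty$, and \eqref{mix} holds.
\end{theorem}

\begin{theorem}[Limit theorems]\label{T3}
Assume (H1) or (H2), and let $f\in\mathcal F_M$ and $w_0\in H$. Let $\psi\in C^1(H)$ satisfy $|\psi(w)|+\|\nabla\psi(w)\|\le C(1+\|w\|^2)$. Put $I_t=\int_0^t\psi(w_r)dr$ and $\sigma_t^2=\mathrm{Var}\,I_t$. Then, almost surely,
\[I_t=\int_0^t\mu_r(\psi)\,dr+O(\sqrt{t\log t})\qquad(t\to\infty).\]
If $\Phi$ is the standard normal distribution function, then for $t\ge1$ with $\sigma_t>0$,
\[\sup_{x\in\R}\big|\PP(I_t-\EE I_t\le\sigma_tx)-\Phi(x)\big|\le Ct/\sigma_t^3.\]
\end{theorem}

The rate is $t^{-1/2}$ when $\sigma_t^2\ge ct$. The observables include energy and enstrophy. The result of \cite{LL22} allows a larger class of observables and normalizes by the limiting variance, which need not exist for general $f$.

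\begin{theorem}[Non-uniqueness]\label{T4}
Let $N>1$.
\begin{enumerate}
\item If $E\subset E_N$, then for every $\nu>0$ there is a smooth periodic $f:\R\to E_N$ for which \eqref{NS} has two distinct periodic invariant measures.
\item If $E=E(k)$ with $|k|^2=N$, and $f=0$, then \eqref{NS} has two distinct stationary measures for all small $\nu$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sublattices]\label{T5}
Suppose that the Fourier supports of the $g_i$ lie in a proper subgroup of $\Z^2$. For every large $\nu$ there is a smooth periodic $f$ such that \eqref{mix} fails for all $\eta,C,\gamma>0$.
\end{theorem}

These results imply the Main Theorem. Under the assumption of part (1), either $\cZ$ contains two vectors of different lengths, or it is the first shell. In the first case $A_\infty=H$ by \cite{HM06} (see also \cite[Theorem 2.5]{LL21}), so (H1) holds. In the second case (H2) holds. Part (2) follows from Theorems \ref{T4} and \ref{T5}, because \eqref{mix} implies uniqueness of the periodic invariant measure, as shown next.

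\section{Contraction on $\cP(H)$: ergodicity and mixing}
We first deduce Theorem \ref{T1} from Theorem \ref{T2}. We then prove irreducibility and the contraction. The bounds on the solution and the analysis of the Malliavin matrix are in the Appendix. We often use that $\rho(w,0)\le\|w\|V(w)\le CV^{3/2}(w)$.

\subsection{Ergodicity and mixing by contraction}
\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{mix} and Lemma \ref{Lyap}, for $s'\le s\le t$,
\[\rho(\cP_{s',t}^*\delta_0,\cP_{s,t}^*\delta_0)\le Ce^{-\gamma(t-s)}\rho(\cP_{s',s}^*\delta_0,\delta_0)\le Ce^{-\gamma(t-s)}.\]
Hence $\mu_t=\lim_{s\to-\infty}\cP_{s,t}^*\delta_0$ exists and is invariant. It is periodic if $f$ is, and $\mu_t(V^4)\le C$ by Fatou's lemma.

If $\phi$ is bounded and Lipschitz, then \eqref{mix} gives $\cP_{s,t}\phi\to\mu_t(\phi)$ as $s\to-\infty$, uniformly on balls. Let $\mu'$ be an invariant measure that is bounded in probability along some sequence $s\to-\infty$. Then $\mu'_t(\phi)=\mu'_s(\cP_{s,t}\phi)\to\mu_t(\phi)$ along that sequence. This proves both uniqueness statements.

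The gradient part of \eqref{obs} is Theorem \ref{T2}. Choose $t_0$ with $e^{-\nu t_0/2}=2/3$, so that $\cP_{s,s+t_0}V^{3/2}\le CV$. For $t\ge s+t_0$ the function $\cP_{s+t_0,t}\phi-\mu_t(\phi)$ has mean zero under $\mu_{s+t_0}$. It is therefore bounded by $Ce^{-\gamma(t-s)}[\phi]V^{3/2}$. Applying $\cP_{s,s+t_0}$ gives \eqref{obs}. For $t<s+t_0$ use Lemma \ref{Lyap} directly.
\end{proof}

\subsection{The irreducibility}
\begin{proposition}\label{irr}
Assume (H1) or (H2). For all $R,\delta>0$,
\[\inf\{\PP(\|w_1\|<\delta):\ w_0\in B_R,\ f\in\mathcal F_M\}>0.\]
\end{proposition}
\begin{proof}
By Lemma \ref{path} and Fatou's lemma, this probability is lower semicontinuous on the weakly compact set of pairs $(w_0,f|_{[0,1]})$. The Wiener measure has full support. So it suffices to find, for fixed $(w_0,f)$, one continuous path $\omega$ that gives $\|w_1\|<\delta$ when used in place of $W$.

Let $\mathcal R(s,u)$ be the closure in $\R\times H$ of the pairs $(t,w_t)$, $t>s$, that can be reached from $u$ at time $s$ with some $\omega$. Write $u\rightsquigarrow u'$ if $(s,u')\in\mathcal R(s,u)$ for all $s$. Translations of $f$ are continuous in $L^2_{\rm loc}$, so Lemma \ref{path} gives two properties.
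\begin{itemize}
\item If $(s',u')\in\mathcal R(s,u)$, then $\mathcal R(s',u')\subset\mathcal R(s,u)$.
\item If $(s_n,u_n)\in\mathcal R(s,u)$, $s_n\to s'$ and $u_n\rightharpoonup u'$ weakly, then $(s',u')\in\mathcal R(s,u)$.
\end{itemize}
For the second one, continue with $\omega=0$ for a time $t$, let $n\to\infty$, and then let $t\to0$.

It is enough to show that $u\rightsquigarrow0$ for every $u$. Indeed, $\frac d{dt}\|w\|\le M$ while $\omega$ is constant. So we may wait until shortly before time $1$, steer into $B_{\delta/2}$, and wait again.

We use one computation three times. Write $w(s+\tau r)=b(r)+y(r)$ for $r\in[0,1]$, where $y(0)=u$, the function $b$ is smooth, and $G\omega(\tau r)=b(r)-b(0)$. Then
\[y'=\tau\big(\nu\Delta y+\tfrac12\tB(y,y)+f\big)+\tB(\tau b,y)+\tau\nu\Delta b+\tfrac\tau2\tB(b,b).\]
In each application, $\tau b$ and the last two terms stay bounded in every Sobolev norm as $\tau\to0$. The energy estimate then bounds $y$ in $L^\infty(0,1;H)$, and \eqref{bil} bounds $y'$ in $L^\infty(0,1;H_{-2})$. Along a subsequence $y(r)$ converges weakly for every $r$, and the first term disappears in the limit.

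First take $b=rh$ with $h\in E$. The limit equation is $y'=0$, so $u\rightsquigarrow u+h$.

Assume (H1). Let $\mathcal L\supset E$ be the linear space of smooth $h$ such that $u\rightsquigarrow u+\lambda h$ for all $u\in H$ and $\lambda\in\R$. For $h\in\mathcal L$ take $b=\tau^{-1/2}h$. That is, translate by $b$, evolve freely for a time $\tau$, and translate back. The limit equation is $y'=\frac12\tB(h,h)$, so $u\rightsquigarrow u+\frac12\tB(h,h)$. Now replace $h$ by $\lambda g/\varepsilon+\varepsilon h$, where $g\in E$ and $\tB(g,g)=0$. Letting $\varepsilon\to0$ gives $\tB(g,h)\in\mathcal L$. Hence $\mathcal L$ contains every $A_n$ and is dense, so $u\rightsquigarrow0$.

Assume (H2), and take $N=1$. Let $|k|=1$ and $b=\tau^{-1}Z(r)$, where $Z:(0,1)\to E(k)$ realizes $\sg\in\cG_k$. The limit satisfies $\Pi y'=L_Z\Pi y$. After a translation in $E$ we get $u\rightsquigarrow\sg\Pi u$. The orbit of $\Pi u$ is bounded, since $q$ is conserved and $\frac12\le\alpha_l\le1$ for $|l|>1$. By Lemma \ref{disp}, a sequence in this orbit converges weakly to the part of $\Pi u$ whose modes are parallel to $k$. Taking $k=(1,0)$ and then $k=(0,1)$ gives $u\rightsquigarrow0$.
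\end{proof}

\subsection{Contraction on $\cP(H)$}
For $h\in L^2(0,t;\R^d)$ let
\[\cA_th=\int_0^tJ_{r,t}Gh(r)\,dr.\]
Let $\cN_t=\ker\cA_t^*$, which is the kernel of the Malliavin matrix $\cA_t\cA_t^*$. The next result is proved in Section \ref{sMal}.

\begin{proposition}\label{mal}
Assume (H1) or (H2). For all $T>0$, $w_0\in H$ and $f\in\mathcal F_M$, the orthogonal projection $P_{\cN_T}$ satisfies $\|P_{\cN_T}J_{0,T}\|\le\sqrt2e^{-2\nu T}$ almost surely.
\end{proposition}

\begin{proposition}[The gradient inequality]\label{grad}
Assume (H1) or (H2). There are $T,R',C$ such that, for all $f\in\mathcal F_M$ and all $\phi$ with $[\phi]<\infty$,
\[[\cP_{0,T}\phi]\le\tfrac12[\phi]+C\osc_{B_{R'}}\phi.\]
\end{proposition}
\begin{proof}
By Lemma \ref{Lyap} we can fix $T$ such that $\sqrt2e^{-2\nu T}\EE V(w_T)<\frac14V(w_0)$ for all $w_0$. Write $J=J_{0,T}$ and $\cA=\cA_T$. We have
\[\ip{\nabla\cP_{0,T}\phi(w_0)}{\xi}=\EE\ip{\nabla\phi(w_T)}{J\xi}.\]
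By \eqref{VJ} there is $R$ such that $\EE V(w_T)\|J\|\le\frac14V(w_0)$ outside $B_R$. It remains to treat $w_0\in B_R$.

Call a random operator $K:H\to L^2(0,T;\R^d)$ \emph{simple} if $K\xi=\sum_iF_i\ip{\xi}{\xi_i}h_i$ is a finite sum of the following kind. The $\xi_i\in H$ and the step functions $h_i$ are deterministic. The $F_i$ are smooth functions of finitely many values of $W$, bounded together with their derivatives. We claim that for each $(w_0,f)$ there is a simple $K$ with
\begin{equation}\label{simple}
\EE\,V(w_T)\|J-\cA K\|<\tfrac14V(w_0).
\end{equation}
Indeed, let $K_\beta=\cA^*(\beta+\cA\cA^*)^{-1}J$. Then $J-\cA K_\beta=\beta(\beta+\cA\cA^*)^{-1}J$ has norm at most $\|J\|$. As $\beta\to0$ it converges in norm to $P_{\cN_T}J$, because $J$ is compact. Proposition \ref{mal} and dominated convergence give \eqref{simple} for $K_\beta$ with small $\beta$. Now $K_\beta$ is a square integrable random compact operator. Simple operators are dense among these, and $V(w_T)\|\cA\|$ is square integrable. The claim follows.

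For fixed simple $K$, the left side of \eqref{simple} is weakly continuous on $B_R\times\mathcal F_M$, by Lemma \ref{path} and \eqref{VJ}. The right side is weakly lower semicontinuous. By compactness, finitely many simple operators suffice for all $(w_0,f)$.

Shifting $W$ by $\varepsilon\int h_i$ adds $\varepsilon Gh_i$ to the force. We may therefore differentiate the Cameron-Martin formula in $\varepsilon$, using \eqref{VJ}. This gives
\[\EE\ip{\nabla\phi(w_T)}{\cA K\xi}=\EE\Big[\big(\phi(w_T)-\phi(0)\big)\sum_i\ip{\xi}{\xi_i}\Big(F_i\int_0^Th_i\,dW-D_{h_i}F_i\Big)\Big].\]
Hence, for $w_0\in B_R$,
\[\|\nabla\cP_{0,T}\phi(w_0)\|\le\tfrac14[\phi]V(w_0)+C\big(\EE|\phi(w_T)-\phi(0)|^2\big)^{1/2}.\]
We have $|\phi(w)-\phi(0)|^2\le C[\phi]^2V^3(w)$ and $\EE V^4(w_T)\le C$. So for large $R'$ the last term is at most $C\osc_{B_{R'}}\phi+\frac14[\phi]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
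Let $\ell(t)=\sup[\cP_{0,t}\phi]$ and $\kappa(t)=\sup\osc_{B_{R'}}\cP_{0,t}\phi$. The suprema are over $f\in\mathcal F_M$ and $[\phi]\le1$. By Lemma \ref{Lyap}, $\kappa$ is bounded and $\ell$ is bounded on $[0,T]$. Proposition \ref{grad} gives
\begin{equation}\label{rec}
\ell(t+T)\le\tfrac12\ell(t)+C\kappa(t),
\end{equation}
so $\ell$ is bounded.

Take two independent solutions starting in $B_{R'}$, and let $\delta\le1$. Let $\vartheta$ be the first integer time at which both have norm less than $\delta$. Given $\varepsilon>0$, Lemma \ref{Lyap} provides $R_1$ such that, at each time, both lie in $B_{R_1}$ with probability at least $1-\varepsilon$. By Proposition \ref{irr} there is $p>0$ with
\[\PP(\vartheta=j+1)\ge p\big(\PP(\vartheta>n)-\varepsilon\big),\qquad0\le j<n.\]
Summing over $j$ gives $\PP(\vartheta>n)\le\varepsilon+1/(np)$.

On $\{\vartheta\le n\}$ use the Markov property at time $\vartheta$ and the bound on $\ell$. On its complement use the Cauchy-Schwarz inequality. For $t\ge n$ we obtain
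\[\kappa(t)\le C\delta+C\big(\varepsilon+1/(np)\big)^{1/2},\]
with $C$ independent of $\delta,\varepsilon,n$. Thus $\kappa(t)\to0$, and $\ell(t)\to0$ by \eqref{rec}. Since $\ell$ is submultiplicative, it decays exponentially.

Fourier projections and the radial retractions onto balls do not increase $\rho$. Composing with them and mollifying, we see that every bounded function with $\rho$-Lipschitz constant $1$ is a bounded pointwise limit of $C^1$ functions $\phi_n$ with $\limsup[\phi_n]\le1$. Kantorovich duality now gives \eqref{mix} for Dirac measures. The general case follows by integrating over a coupling.
\end{proof}

\section{Strong law of large numbers and central limit theorem}
We use the perturbation method of Nagaev \cite{Nag57}, applied to a product of different operators.

\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{obs}, fix $T\ge1$ such that $\|\cP_{s,t}\phi\|_\eta\le\frac14\|\phi\|_\eta$ whenever $t-s\ge T$ and $\mu_t(\phi)=0$. For complex $\zeta$ and complex valued $\phi$ define
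\[\cP^\zeta_{s,t}\phi(w_s)=\EE\Big[\exp\Big(\zeta\int_s^t\psi(w_r)dr\Big)\phi(w_t)\Big].\]
Differentiate in the initial value and apply Lemma \ref{Lyap} with $p=1$. For small $|\zeta|$ and $t-s\le2T$ this gives $\|\cP^\zeta_{s,t}-\cP_{s,t}\|\le C|\zeta|$ on $C^1_\eta$.

Let $\varkappa=1/(2V(w_0))$. Suppose that $T\le t-s\le2T$, $\mu_t(\phi)=0$ and $\|\phi\|_\eta\le\varkappa$. If $|\zeta|\le r_0$, with $r_0$ small and independent of $s,t,\phi$, then
\[\cP^\zeta_{s,t}(1+\phi)=\lambda(1+\tilde\phi),\qquad|\lambda-1|\le\tfrac12,\quad\mu_s(\tilde\phi)=0,\quad\|\tilde\phi\|_\eta\le\varkappa.\]
For $t\ge T$, divide $[0,t]$ into $n\le t$ intervals of this length and iterate, starting from $\phi=0$. We obtain
\[\EE e^{\zeta I_t}=\lambda_1(\zeta)\cdots\lambda_n(\zeta)\big(1+\tilde\phi(w_0)\big).\]
Each factor is holomorphic in $\zeta$ and lies within $\frac12$ of $1$. Hence $\Lambda_t(\zeta)=\log\EE e^{\zeta I_t}$ is holomorphic for $|\zeta|<r_0$, and $|\Lambda_t|\le Ct$. For $1\le t\le T$ the same follows from the operator bound alone.

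Cauchy's estimates give $|\Lambda_t''|+|\Lambda_t'''|\le Ct$ for $|\zeta|\le r_0/2$. In particular $\sigma_t^2\le Ct$. Taylor's formula yields
\[\big|\EE e^{ix(I_t-\EE I_t)/\sigma_t}-e^{-x^2/2}\big|\le C\frac{t}{\sigma_t^3}|x|^3e^{-x^2/4},\qquad|x|\le c\,\sigma_t^3/t.\]
Esseen's smoothing inequality gives the Berry-Esseen bound.

For real $\zeta$ the same estimates give $\PP(|I_t-\EE I_t|\ge x)\le2e^{-c\min(x,x^2/t)}$. By Lemma \ref{Lyap}, the integrals $\int_n^{n+1}|\psi(w_r)|dr$ have a uniformly bounded exponential moment. By \eqref{obs}, $\EE I_t=\int_0^t\mu_r(\psi)dr+O(1)$. The strong law now follows from the Borel-Cantelli lemma.
\end{proof}

\section{More degenerate noise implies loss of mixing}
In this section we prove Theorems \ref{T4} and \ref{T5}. Throughout, $N>1$ and $m=-q$. Note that
\begin{equation}\label{mlow}
m(u)\le N\sum_{l\text{ low}}|u_l|^2.
\end{equation}
For a sublattice $\Gamma\subset\Z^2$, let $H_\Gamma$ be the space of $u\in H$ with Fourier support in $\Gamma$.

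\subsection{An invariant cone}
Suppose that the force and the noise take values in $E_N$. Then $v=\Pi w$ solves
\begin{equation}\label{veq}
\dot v=\nu\Delta v+\Pi\tB(Y,v)
\end{equation}
with $Y=w-v/2$. The nonlinearity conserves $q$, and $|\alpha_l|\ge1/(N+1)$ off the shell. Therefore
\begin{equation}\label{cone}
\frac d{dt}m(v)+2\nu N\,m(v)=2\nu\sum_l|l|^2\alpha_l^2|v_l|^2\ge\frac{2\nu}{(N+1)^2}\|v\|_1^2.
\end{equation}
In particular the cone $\{m>0\}$ is invariant. The inequality \eqref{cone} also holds for solutions of \eqref{veq} with $Y(t)\in E_N$.

Let $H'\subset H$ be a closed subspace spanned by Fourier modes, and put $K_N=8N(N+1)^2$. We say that $Z\in L^2(0,1;E_N)$ \emph{stirs} $H'$ if
\[\int_0^1\|u\|_1^2\,dr>K_N\,m(u)\]
for every nonzero solution $u\in L^2(0,1;H_1\cap H'\cap E_N^\perp)$ of $u'=L_Zu$. Recall that $m(u)$ is constant along such solutions.

\begin{lemma}\label{gain}
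Let $\cQ\subset L^2(0,1;E_N)$ be a compact set of paths that stir $H'$. There is $\delta>0$ with the following property. Let $v$ be an $H'\cap E_N^\perp$ valued solution of \eqref{veq} and \eqref{cone} on $[0,\tau]$ with $m(v(0))>0$. If $\nu\tau<\delta$ and $\dist(\tau Y(\tau\,\cdot),\cQ)<\delta$ in $L^2(0,1;H)$, then
\[m(v(\tau))\ge e^{6\nu N\tau}m(v(0)).\]
\end{lemma}
\begin{proof}
Put $u(r)=v(\tau r)$ and normalize $m(u(0))=1$. If $\int_0^1\|u\|_1^2>K_N$ and $16\nu N\tau\le1$, then \eqref{cone} gives
\[e^{2\nu N\tau}m(v(\tau))\ge1+16\nu N\tau\ge e^{8\nu N\tau}.\]
So if the lemma fails, there are sequences with $\int_0^1\|u_n\|_1^2\le K_N$, $\nu_n\tau_n\to0$ and $\tau_nY_n(\tau_n\cdot)\to Z\in\cQ$. By \eqref{bil}, $u_n'$ is bounded in $L^1(0,1;H_{-1})$. The Aubin-Lions-Simon lemma \cite{Sim87} gives a subsequence converging in $L^2(0,1;H)$. Its limit solves $u'=L_Zu$ and has $\int_0^1\|u\|_1^2\le K_N$. Also $m(u)\ge1$, because $m(u_n(r))\ge e^{-2\nu_nN\tau_n}$. This is impossible since $Z$ stirs $H'$.
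\end{proof}

\begin{proposition}\label{crit}
Let $H'=H_\Gamma$ contain a low mode, and let $\cQ,\delta$ be as in Lemma \ref{gain}. Suppose that $f$ is $\tau$-periodic, that $\nu\tau<\delta$, and that the force and the noise take values in $E_N\cap H'$. Let $z$ be the $E_N$ valued Ornstein-Uhlenbeck solution whose law is periodic. If
\[\PP\big(\dist(\tau z(\tau\,\cdot),\cQ)<\delta\big)>\tfrac12,\]
then $\cP_{0,\tau}$ has an invariant probability measure that is not concentrated on $E_N$.
\end{proposition}
\begin{proof}
Suppose not. The equation on $E_N$ is linear and stable, so the law $\mu^0$ of $z(0)$ is then the only invariant probability measure of $\cP_{0,\tau}$. Start from $w_0\in H'$ with $m(w_0)>0$. The laws of $w_{j\tau}$ are tight by Lemmas \ref{path} and \ref{Lyap}. Their Ces\`aro means therefore converge to $\mu^0$.

Let $\pi(u)$ be the probability that $\dist(\tau Y(\tau\,\cdot),\cQ)<\delta$ for the solution starting at $u$. This function is lower semicontinuous, and $\mu^0(\pi)>\frac12$. So $\sum_{j<n}\EE\pi(w_{j\tau})\ge n/2$ for large $n$. By \eqref{cone}, $\log m$ loses at most $2\nu N\tau$ in any period. By Lemma \ref{gain}, it gains at least $6\nu N\tau$ in a period where the above event occurs. Hence
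\[\EE\log m(w_{n\tau})\ge\log m(w_0)+2\nu N\tau n\]
for large $n$. This contradicts \eqref{mlow} and Lemma \ref{Lyap}.
\end{proof}

\subsection{Noise on one shell}
\begin{lemma}\label{stir}
Suppose that for each low mode $l$ of $H'$ we are given $k(l)$, not parallel to $l$, with $|k(l)|^2=N$. Then some smooth compactly supported $Z:(0,1)\to\bigcup_lE(k(l))$ stirs $H'$.
\end{lemma}
\begin{proof}
Fix $l$, $k=k(l)$ and $\varepsilon>0$. The orbit $\cG_ke_l$ is unbounded. Otherwise Lemma \ref{disp} would make all low modes of some $\sg e_l$ small, contradicting \eqref{mlow} and $m(\sg e_l)=m(e_l)>0$.

Choose $\sg$ with $\|\sg e_l\|\ge1/\varepsilon$, and put $\chi=\sg^*\sg e_l/\|\sg e_l\|^2$, using the Hermitian product. Then $\chi$ is supported on $l+\Z k$, $\chi_l=1$ and $|\ip u\chi|\le\varepsilon\|\sg u\|$. For $p=1,\dots,P$ let $\mathsf t_p$ be the translation by a vector $x_p$ with $k\cdot x_p=2\pi p/P$. Then $\sg_p=\mathsf t_p^{-1}\sg\mathsf t_p$ belongs to $\cG_k$, and
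\[\frac1P\sum_pe^{-il\cdot x_p}\ip{\mathsf t_pu}{\chi}=\sum_{n\in P\Z}u_{l+nk}\bar\chi_{l+nk}.\]
For large $P$ the terms with $n\neq0$ contribute at most $\varepsilon\|u\|$. Thus
\[|u_l|\le\varepsilon\Big(\|u\|+\frac1P\sum_p\|\sg_pu\|\Big).\]

Divide $[0,1]$ into equal parts, one for each low mode and a first one on which $Z=0$. Divide the part belonging to $l$ into $P$ equal slots. In the $p$-th slot let $Z$ apply $\sg_p$, vanish during half of the slot, and then apply $\sg_p^{-1}$. Solutions of $u'=L_Zu$ then satisfy $|u_l(0)|\le C_N\varepsilon\int_0^1\|u\|\,dr$ for each low $l$. By \eqref{mlow}, $Z$ stirs $H'$ when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(1)]
The shell is invariant under rotation by $\pi/2$, so Lemma \ref{stir} gives a path $Z$ that stirs $H$. Extend it periodically and put
\begin{equation}\label{force}
\bar z(t)=\tau^{-1}Z(t/\tau),\qquad f=\dot{\bar z}-\nu\Delta\bar z.
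\end{equation}
Then $z-\bar z$ is a stationary Ornstein-Uhlenbeck process whose law does not depend on $\tau$. So Proposition \ref{crit} applies with $\cQ=\{Z\}$ when $\tau$ is small. Each invariant measure of $\cP_{0,\tau}$ extends to a $\tau$-periodic invariant measure of \eqref{NS}.
\end{proof}

For $f=0$ the stirring must come from the noise. The next lemma is a form of the instability of Kolmogorov flows, which goes back to \cite{MS61}.

\begin{lemma}\label{kolm}
Let $|k|^2=N>1$. There are $\Theta>0$ and a lattice $\Gamma\ni k$ containing a low mode, such that every constant path $Z\in E(k)$ with $\|Z\|\ge\Theta$ stirs $H_\Gamma$.
\end{lemma}
\begin{proof}
By symmetry let $k=(b,a)$ with $0\le b\le a$. Take $l=(a-1,-b)$ and $\Gamma=\Z k+\Z l$. Then
\[|l|^2=N-2a+1,\qquad|l\times k|=N-a\ge N/2,\qquad|l+k|^2=N+(a-1)^2+(b-1)^2-1.\]
Hence the low modes of $\Gamma$ lie on the lines $\pm l+\Z k$. On $l+\Z k$ the only low mode is $l$, unless $N=2$. If $N=2$, then $|\alpha_n|\le1$ along the whole line. By translation invariance we may take $Z$ to be a multiple of $z=ie_k-ie_{-k}$. Let $L$ be the restriction of $L_z$ to the line $l+\Z k$.

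\emph{Step 1: $L$ has no eigenvector with $q<0$.} Since $q$ is conserved, the eigenvalue would be imaginary. Use \eqref{line} and take a real or imaginary part. We would get a real sequence $p_n=\alpha_nu_n$ in $\ell^2$, with $\sum p_n^2/\alpha_n<0$, and a real $\lambda$ such that
\[\lambda p_n/\alpha_n=p_{n-1}+p_{n+1}\quad\text{if }\alpha_n\ne0,\qquad p_n=0\quad\text{if }\alpha_n=0.\]
Sums containing $1/\alpha_n$ omit the sites where $\alpha_n=0$. Replacing $p_n$ by $(-1)^np_n$, we may assume $\lambda\ge0$.

Suppose $\lambda<2$. Since $\alpha_n=1+O(n^{-2})$, the positive definite form $p_n^2+p_{n+1}^2-\lambda p_np_{n+1}$ changes by a factor $1+O(n^{-2})$ at each step. It tends to zero, so $p_n=0$ for large $|n|$. The recursion then gives $p=0$.

Suppose $\lambda\ge2$. If $N=2$, then $\lambda^2\sum p_n^2\le\sum(p_{n-1}+p_{n+1})^2<4\sum p_n^2$, which is false. If $N\ne2$, multiply the equations with $n\ne0$ by $p_n$, sum them, and use the equation at $n=0$. This gives
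\[\lambda\sum_{n\ne0}p_n^2/\alpha_n-2\sum_{n\ne-1,0}p_np_{n+1}=\lambda p_0^2/\alpha_0.\]
The left side is nonnegative and $\alpha_0<0$. So $p_0=0$, which contradicts $q<0$.

\emph{Step 2.} Suppose that the lemma fails. Discard the lines without low modes, on which $m\le0$, and use that $u$ is real. We find $\Theta_n\to\infty$ and solutions of $u_n'=Lu_n$ with $m(u_n)=1$ and $\Theta_n^{-1}\int_0^{\Theta_n}\|u_n\|_1^2\le K_N$. Choose $0\le\chi\in C_c^\infty(0,1)$ with integral one, and put
\[C_n=\Theta_n^{-1}\int_0^{\Theta_n}\chi(r/\Theta_n)\,u_n(r)\otimes\overline{u_n(r)}\,dr.\]
By the $H_1$ bound, a subsequence converges in trace norm to some $C_\infty\ge0$ with $\mathrm{tr}(C_\infty S)=-1$. Integration by parts gives $LC_\infty+C_\infty L^*=0$. Since $SL+L^*S=0$, the operator $C_\infty S$ commutes with $L$.

The nonzero eigenvalues of $C_\infty S$ are those of the self-adjoint operator $C_\infty^{1/2}SC_\infty^{1/2}$. So one of them, say $-\beta$, is negative. Its eigenspace is finite dimensional and invariant under $L$. Every nonzero $u$ in it has $q(u)=-\beta^{-1}\ip{C_\infty Su}{Su}<0$. This contradicts Step 1.
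\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(2)]
Let $z$ be the stationary solution in $E(k)$. The law of $\sqrt\nu z(0)$ is a nondegenerate Gaussian that does not depend on $\nu$. Choose $0<c_1<c_2$ such that $c_1\le\sqrt\nu\|z(0)\|\le c_2$ with probability greater than $\frac34$. Let $\cQ$ consist of the constant paths $Z\in E(k)$ with $\Theta\le\|Z\|\le\Theta c_2/c_1$, and let $\tau=\Theta\sqrt\nu/c_1$.

Then $\tau z(0)\in\cQ$ with probability greater than $\frac34$, and $\EE\|z(t)-z(0)\|^2\le Ct$ uniformly in $\nu$. For small $\nu$, Proposition \ref{crit} therefore gives a measure $\mu=\cP_{0,\tau}^*\mu$ with $\mu(E_N)<1$. The measure $\tau^{-1}\int_0^\tau\cP_{0,t}^*\mu\,dt$ is stationary. Since $E_N$ is invariant, $\cP_{0,t}^*\mu(E_N)\le\mu(E_N)$ for $t\le\tau$. So this stationary measure differs from the law of $z(0)$.
\end{proof}

\subsection{Noise on a sublattice}
\begin{proof}[Proof of Theorem \ref{T5}]
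If $w$ solves \eqref{NS} with viscosity $1$, force $f$ and noise $\nu^{-3/2}G$, then $\nu w(\nu t)$ solves it with viscosity $\nu$, force $\nu^2f(\nu t)$ and noise $G$. So we may take $\nu=1$ and noise $\varepsilon G$ with $\varepsilon$ small.

Choose a proper sublattice $\Gamma$ of rank two that contains the forced modes, and put $F=H_\Gamma$. If $\Gamma$ contains no unit vector, let $k$ be a shortest nonzero vector of $\Gamma$, and let $l$ be a unit vector not parallel to $k$. Otherwise we may assume $\Gamma=\Z\times p\Z$ with $p\ge2$, and we take $k=(2,0)$ and $l=(0,1)$. Put $N=|k|^2$. In both cases $l\notin\Gamma$ is low and not parallel to $k$, and every low mode in $\Gamma$ is parallel to $k$.

Let $H'\subset F^\perp$ be spanned by the modes on $\pm l+\Z k$. Lemma \ref{stir} gives an $E(k)$ valued path $Z$ that stirs $H'$. Define $\bar z$ and $f$ by \eqref{force}, with $\tau$ less than the $\delta$ of Lemma \ref{gain}. Let $\mathcal M$ be the period map of $\dot\xi=\Delta\xi+\tB(\bar z,\xi)$. It is compact and preserves $F$ and $F^\perp$.

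By Lemma \ref{gain} with $Y=\bar z$, the spectral radius of $\mathcal M$ on $F^\perp$ exceeds one. On $F$ it is less than one, for the following reason. The modes parallel to $k$ solve the heat equation. For the remaining part, $q$ is comparable to $\|\Pi\xi\|^2$ and decays exponentially by \eqref{cone}. Its components on the shell solve $\dot\xi_j=-N\xi_j+O(\|\Pi\xi\|)$ and so decay as well.

Split $F^\perp=X_u\oplus X_s$, where $X_u\neq0$ corresponds to the eigenvalues of modulus greater than one. There are equivalent norms $|\cdot|$, a number $\lambda>1$ and a neighborhood $\mathcal U$ of $\mathcal M$ with the following properties. Every operator in $\mathcal U$ that preserves $F$ and $F^\perp$ has norm at most $1/\lambda$ on $F$. On $F^\perp$ it preserves the cone $\{|\xi_s|\le|\xi_u|\}$ and multiplies $|\xi_u|$ there by at least $\lambda$.

For $w_0\in F$ the solution stays in $F$, and $J_{0,t}$ preserves $F$ and $F^\perp$. Without noise, $w_0=0$ gives $w=\bar z$ and $w_\tau=0$. By Lemma \ref{path} there are a ball $\mathcal B\subset F$ around $0$, in the norm $|\cdot|$, and $\delta'>0$ such that
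\[w_0\in\mathcal B,\quad\sup_{[0,\tau]}|\varepsilon W|\le\delta'\qquad\Longrightarrow\qquad w_\tau\in\mathcal B,\quad J_{0,\tau}\in\mathcal U.\]
For small $\varepsilon$ the event on the left has probability $p_0>1/\lambda$. Taking $w_0=0$ and $0\ne\xi\in X_u$, we get $\EE\|J_{0,n\tau}\xi\|\ge c(p_0\lambda)^n$.

The function $\dist(\cdot,F)$ is $1$-Lipschitz for $\rho$ and vanishes along the solution starting at $0$. By Fatou's lemma,
\[\liminf_{h\to0}\frac{\rho(\cP^*_{0,n\tau}\delta_0,\cP^*_{0,n\tau}\delta_{h\xi})}{\rho(0,h\xi)}\ge\frac{\EE\|J_{0,n\tau}\xi\|}{\|\xi\|}.\]
The right side tends to infinity with $n$, so \eqref{mix} fails.
\end{proof}

\section{Appendix}
Section \ref{sB} collects bounds on the solution. Section \ref{sD} proves the lemma on shear flows used above. Section \ref{sMal} proves Proposition \ref{mal}.

\subsection{Bounds of the solution}\label{sB}
Replace $W$ by a continuous path $\omega$ with $\omega(0)=0$. The following facts are classical; see \cite[Chapter 2]{KS12}. There is a unique solution $w\in C([0,T];H)\cap L^2(0,T;H_1)$. It is $C^1$ in $(w_0,f)$, and for every $\delta>0$,
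\begin{equation}\label{wreg}
w-G\omega\in L^2(\delta,T;H_2)\cap W^{1,2}(\delta,T;H)\subset C([\delta,T];H_1).
\end{equation}
All these norms are bounded on bounded sets of data. The operator $J_{0,T}$ is compact. Since $|\ip{\tB(w,\xi)}{\xi}|\le C\|w\|_1\|\xi\|_1^{1/2}\|\xi\|^{3/2}$, we have
\begin{equation}\label{Jb}
\|J_{r,t}\|\le\exp\Big(C\int_r^t\|w\|_1^{4/3}\Big).
\end{equation}

\begin{lemma}\label{path}
Suppose that $w_0^n\rightharpoonup w_0$ in $H$, that $f^n\rightharpoonup f$ in $L^2(0,T;H)$ with $f^n\in\mathcal F_M$, and that $\omega^n\to\omega$ uniformly. Then $w^n\to w$ in $L^2(0,T;H_{1/2})$, $w^n_T\to w_T$ in $H$, and $\sup_r\|J^n_{r,T}-J_{r,T}\|\to0$.
\end{lemma}
\begin{proof}
The functions $w^n-G\omega^n$ are bounded in $L^2(H_1)\cap W^{1,2}(H_{-1})$, and $w^n_T$ is bounded in $H_1$. Compactness and uniqueness of the solution give the first two claims. Let $\xi^n,\xi$ solve the linearized equations with the same initial value. By \eqref{bil},
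\[\tfrac d{dt}\|\xi^n-\xi\|^2\le C\|w^n\|_{1/2}^2\|\xi^n-\xi\|^2+C\|w^n-w\|_{1/2}^2\|\xi\|^2.\]
Gronwall's lemma gives the third claim.
\end{proof}

The next estimate is a variant of \cite[Lemma 5.1]{HM08}.

\begin{lemma}[The Lyapunov structure]\label{Lyap}
For $f\in\mathcal F_M$, $1\le p\le4$ and $t\ge0$,
\[\EE\Big[V^p(w_t)\exp\Big(\frac{\eta\nu}2e^{-\nu t/2}\int_0^t\|w\|_1^2\Big)\Big]\le CV(w_0)^{pe^{-\nu t/2}},\]
where $C$ does not depend on $t$. Consequently, for $t\le T$ and any $n$,
\begin{equation}\label{VJ}
\EE\Big[V^p(w_t)\sup_{r\le r'\le t}\|J_{r,r'}\|^n\Big]\le C_{T,n}V(w_0)^{pe^{-\nu t/2}}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi(r)=e^{-\nu(t-r)/2}$. It\^o's formula for $\chi\|w\|^2$ gives
\[\|w_t\|^2+\nu\int_0^t\chi\|w\|_1^2\le e^{-\nu t/2}\|w_0\|^2+C+\mathsf M_t,\]
where $\mathsf M$ is a martingale with $[\mathsf M]_t\le4\mathcal B_0\int_0^t\chi\|w\|_1^2$. Multiply by $\lambda=p\eta\le\nu/(4\mathcal B_0)$. Half of the integral term dominates $\frac{\lambda^2}2[\mathsf M]_t$, and $\EE\exp(\lambda\mathsf M_t-\frac{\lambda^2}2[\mathsf M]_t)\le1$. This proves the first estimate. The second follows from \eqref{Jb} and Young's inequality.
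\end{proof}

\subsection{Dispersion by shear flows}\label{sD}
\begin{lemma}\label{disp}
Let $|k|^2=N$. Let $u$ belong to the complexification of $E_N^\perp$, and suppose that $\cG_ku$ is bounded in $L^2$. If $\Lambda$ is a finite set of modes that are off the shell and not parallel to $k$, then
\[\inf_{\sg\in\cG_k}\sum_{l\in\Lambda}|(\sg u)_l|^2=0.\]
\end{lemma}
\begin{proof}
We may keep only the finitely many lines that meet $\Lambda$, so that the $L_z$ are bounded. Fix $l\in\Lambda$ and use the notation of \eqref{line}. The line $l+\Z k$ has at most two points in the closed disc of radius $|k|$. Replacing $k$ by $-k$ if necessary, we may therefore assume that $\alpha_n\ne0$ for all $n\ge0$.

For a bounded real sequence $\phi_n$ put $\Psi_l(u)=\sum\phi_n\alpha_n|u_n|^2$ and $\kappa_n=\alpha_n\alpha_{n+1}(\phi_{n+1}-\phi_n)$. Along $u'=L_zu$ we have $\Psi_l'=2c\sum\kappa_n\mathrm{Re}(au_n\bar u_{n+1})$. Differentiate again and add the results for $a=1$ and $a=i$. The terms containing $a^2$ cancel, leaving
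\[\sum_{a=1,i}\frac{d^2}{dr^2}\Big|_{r=0}\Psi_l(e^{rL_z}u)=4c^2\sum_n(\kappa_n-\kappa_{n-1})\alpha_n|u_n|^2.\]
Choose $\phi_n=0$ for $n\le0$, and define $\phi_n$ for $n>0$ by $\kappa_n=(1-n/P)_+/(4c^2\alpha_0)$, $n\ge0$. The sequence $\phi$ is eventually constant. The right side above becomes $|u_l|^2+O(\|u\|^2/P)$.

The form $\Psi=\sum_{l\in\Lambda}\Psi_l$ is bounded on the orbit. Choose $\sg$ such that $\Psi(\sg u)$ is within $r^4$ of the supremum. Taylor's formula at the times $\pm r$ shows that both second derivatives at $\sg u$ are at most $C_Pr^2$. Hence $\sum_{l\in\Lambda}|(\sg u)_l|^2\le C_Pr^2+C/P$. Let $r\to0$ and then $P\to\infty$.
\end{proof}

\subsection{The Malliavin matrix}\label{sMal}
We need two lemmas. The first separates Brownian motion from a force with no regularity in time. No adaptedness is required in it.

\begin{lemma}\label{cov}
Let $f\in L^\infty(0,T;H)$ be deterministic. Almost surely the following holds. If $I\subset[0,T]$ is a compact interval, $a,b_i\in W^{1,2}(I)$, $Y\in W^{1,2}(I;H)$ and
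\[a+\sum_ib_iW_i+\ip Yf=0\quad\text{a.e.\ on }I,\]
then every $b_i$ vanishes on $I$.
\end{lemma}
\begin{proof}
For a dyadic subinterval $Q$ of $[0,T]$, let $\Delta_Qu$ be the mean of $u$ over the right half of $Q$ minus its mean over the left half. Within generation $n$, the variables $\gamma_{Q,i}=\Delta_QW_i$ are independent centered Gaussians of variance $|Q|/3$. Almost surely, as $n\to\infty$,
\[\max|\gamma_{Q,i}|\to0,\qquad\sum_{Q\subset Q_0}\gamma_{Q,i}\gamma_{Q,j}\to\tfrac13\delta_{ij}|Q_0|\quad\text{for every dyadic }Q_0.\]
Let $\mathsf N_{n,j}$ be the largest norm of a partial sum, taken from left to right, of the terms $\gamma_{Q,j}\Delta_Qf$ of generation $n$. Doob's inequality and Bessel's inequality for the Haar system give
\[\sum_n\EE\mathsf N_{n,j}^2\le C\sum_{\text{all }Q}|Q|\,\|\Delta_Qf\|^2\le C\|f\|_{L^2(0,T;H)}^2.\]
So $\mathsf N_{n,j}\to0$ almost surely. Fix a path with these properties.

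Apply $\Delta_Q$ to the identity, multiply by $\gamma_{Q,j}$, and sum over the $Q\subset Q_0\subset I$ of generation $n$. The functions $a,b_i,Y$ have bounded variation. Freezing them at the left endpoint $t_Q$ of each $Q$ causes a total error $O(\max|\gamma_{Q,j}|)$. Summation by parts gives $\sum\ip{Y(t_Q)}{\gamma_{Q,j}\Delta_Qf}=O(\mathsf N_{n,j})$. The remaining sum tends to $\frac13\int_{Q_0}b_j$. This integral therefore vanishes for every dyadic $Q_0\subset I$.
\end{proof}

For the second lemma take $N=1$, let $\mathcal I=\{k\in\Z^2:|k|>1\}$, and extend $\ip\cdot\cdot$ bilinearly. A \emph{banded} operator is a finite sum of maps $e_k\mapsto x(k)e_{k+j}$, $k\in\mathcal I$, where $e_{k+j}$ is read as $0$ if $k+j\notin\mathcal I$. It has \emph{order} $n$ if $|x(k)|\le C|k|^n$.

Let $\fg$ be the complex Lie algebra generated by the four operators $L_j=L_{e_j}$, $|j|=1$. Every element of $\fg$ has order one. Indeed, outside a finite set the coefficients of $L_j$ are smooth symbols of order one in $k$. The commutator of $e_k\mapsto x(k)e_{k+j}$ and $e_k\mapsto x'(k)e_{k+j'}$ has coefficient
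\[\big(x(k+j')-x(k)\big)x'(k)-\big(x'(k+j)-x'(k)\big)x(k),\]
which is again such a symbol.

Let $\bar\fg$ consist of the limits of sequences in $\fg$ that use a fixed finite set of shifts and whose coefficients satisfy $\sup_k|k|^n|x_p(k)-x(k)|\to0$ for every $n$. This is also a Lie algebra. It is stable under complex conjugation, which sends $e_k$ to $e_{-k}$. Define
\[(u\wedge u')\xi=\ip{Su'}{\xi}u-\ip{Su}{\xi}u'.\]

\begin{lemma}\label{lie}
We have $e_a\wedge e_b\in\bar\fg$ for all $a,b\in\mathcal I$.
\end{lemma}
\begin{proof}
By \eqref{Bjk}, $L_j=\sum(a\times b)\,e_a\wedge e_b$, where the sum is over the unordered pairs in $\mathcal I$ with $a+b=j$. Every $X\in\bar\fg$ is skew for the form $\ip{S\cdot}{\cdot}$, so $[X,u\wedge u']=Xu\wedge u'+u\wedge Xu'$.

The operator $D=[L_{(1,0)},L_{(-1,0)}]$ is diagonal. By \eqref{Bjk}, $De_k=d(k)e_k$ with
\[d(k)=\frac{4k_1k_2^2(|k|^2-1)}{|k|^2\big((|k|^2+1)^2-4k_1^2\big)},\qquad|d(k)|\le\frac{8|k|}{3\sqrt3\,(|k|^2-1)}.\]
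The function $d$ is odd in $k_1$, is even in $k_2$, and vanishes on the axes. The bound gives $|d(k)|<8/25$ for $|k|^2\ge26$. The remaining values with $k_1,k_2\geq1$ are as follows, to three decimals; $d(2,1)=8/25$ exactly.
\[\begin{array}{c|cccc}
&k_2=1&k_2=2&k_2=3&k_2=4\\\hline
k_1=1&.400&.400&.277&.188\\
k_1=2&.320&.431&.369&.286\\
k_1=3&.127&.277&.314&.288\\
k_1=4&.058&.161&.226&
\end{array}\]
The terms of $L_{(0,1)}$ are multiples of $e_{(k_1,k_2+1)}\wedge e_{-k}$ with $k_1\ne0$. Each is an eigenvector of $\mathrm{ad}\,D$ with eigenvalue $d(k_1,k_2+1)-d(k)$. Put $b=(2,0)$, and recall that $(\pm1,0)\notin\mathcal I$. By the table, the terms
\[e_{(2,1)}\wedge e_{-b}\quad\text{and}\quad e_{(-2,1)}\wedge e_b\]
have eigenvalues $8/25$ and $-8/25$, and all other eigenvalues have smaller modulus. The eigenvalues are $O(1/|k|)$. So the even and the odd iterates of $\frac{25}8\mathrm{ad}\,D$, applied to $L_{(0,1)}$, converge in the sense above. Adding and subtracting the two limits shows that both terms lie in $\bar\fg$.

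Remove these two terms from $L_{(0,1)}$, and remove their conjugates from $L_{(0,-1)}$. Together with $L_{(\pm1,0)}$ this gives four operators $L'_j\in\bar\fg$ that annihilate $e_{\pm b}$. Let $\mathcal I'=\mathcal I\setminus\{\pm b\}$. Then $L_j'e_c$ is a nonzero multiple of $e_{c+j}$ whenever $c,c+j\in\mathcal I'$ and $c\times j\ne0$.

These steps connect $\mathcal I'$. The rows with $|k_2|\ge2$ are joined by the column $k_1=3$, and every other point of $\mathcal I'$ is joined vertically to one of those rows. Since $[L_j',e_c\wedge e_b]=L_j'e_c\wedge e_b$, we get $e_c\wedge e_b\in\bar\fg$ for all $c\in\mathcal I'$. By conjugation, $e_c\wedge e_{-b}\in\bar\fg$ as well. Finally, for $c,c'\in\mathcal I'$,
\[[e_c\wedge e_b,e_{c'}\wedge e_{-b}]=\alpha_b\,e_{c'}\wedge e_c-\alpha_c\,\delta_{c,-c'}\,e_b\wedge e_{-b}.\]
Exchanging $c$ and $c'$ changes the sign of the first term only. So both terms belong to $\bar\fg$.
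\end{proof}

\begin{proof}[Proof of Proposition \ref{mal}]
We work on the event of Lemma \ref{cov}. Let $0<t\le T$ and $\varphi\in\cN_t$, and put $U(r)=J_{r,t}^*\varphi$. Then $U(r)\perp E$ for $r\in[0,t]$, and for smooth $\xi$,
\begin{equation}\label{adj}
\tfrac d{dr}\ip U\xi=-\ip{U}{\nu\Delta\xi+\tB(w,\xi)}.
\end{equation}
By duality from \eqref{bil}, $\|\tB(w,\cdot)^*U\|_n\le C\|w\|_1\|U\|_{n+1}$ for $n=0,1$. Using \eqref{wreg} and the $L^2$ regularity of the heat equation twice, we find that on compact subintervals of $(0,t)$,
\begin{equation}\label{Ureg}
U\in W^{1,2}(H_1)\cap C(H_2).
\end{equation}

Assume (H1). If $\ip Uh\equiv0$ for a smooth $h$, then \eqref{adj} gives
\[\ip{U}{\nu\Delta h+\tB(w-GW,h)}+\sum_i\ip{U}{\tB(g_i,h)}W_i=0.\]
By Lemma \ref{cov}, $\ip U{\tB(g_i,h)}\equiv0$. By induction $U\perp A_\infty=H$. So $\cN_T=0$.

From now on assume (H2). Write $w=z+v$ with $z\in E_1$ and $v=\Pi w$. By \eqref{wreg}, locally in time, $v\in W^{1,2}(H)\cap C(H_1)$ and $z-GW\in W^{1,2}$. Moreover
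\[\dot v=\nu\Delta v+L_zv+\tfrac12\Pi\tB(v,v)+\Pi f.\]

\emph{Step 1: $U(r)$ and $Sv(r)$ are linearly dependent for all $r\in[0,t]$.} Taking $\xi\in E_1$ in \eqref{adj} gives $\ip U{L_jv}\equiv0$. Suppose that $X\in\fg$ and $\ip U{Xv}\equiv0$. Differentiating in time, we obtain
\[\ip{U}{[X,L_z]v}+a+\ip{X^{\mathsf T}U}{f}=0,\]
where
\[a=\nu\ip U{[X,\Delta]v}+\tfrac12\ip{X^{\mathsf T}U}{\tB(v,v)}-\ip U{\tB(v,Xv)}.\]
The operator $X$ has order one, and $[X,\Delta]$ has order two. By \eqref{Ureg} and \eqref{bil}, the functions $a$ and $\ip U{[X,L_j]v}$ are locally in $W^{1,2}$, and $X^{\mathsf T}U$ is locally in $W^{1,2}(H)$. Substitute $z=GW+(z-GW)$, and apply Lemma \ref{cov} to the real and imaginary parts. It gives $\ip U{[X,L_{g_i}]v}\equiv0$ for all $i$. By linearity, $\ip U{[X,L_j]v}\equiv0$ for all $j$.

By induction $\ip U{Xv}\equiv0$ for all $X\in\fg$, and then for all $X\in\bar\fg$. Lemma \ref{lie} gives $U_a(Sv)_b=U_b(Sv)_a$ for all $a,b\in\mathcal I$. This proves the claim on $(0,t)$, and on $[0,t]$ by continuity. In particular,
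\begin{equation}\label{dim}
\dim\cN_t\le1\quad\text{whenever }v(t)\ne0.
\end{equation}

\emph{Step 2: for each $t>0$, the event
\[\Xi_t=\{v(t)\ne0,\ \ \Pi f(t)+2\nu\Delta v(t)\in\R\,v(t)\}\]
has probability zero.} Take a real orthonormal basis $\phi_n$ of $E_1^\perp$ with $-\Delta\phi_n=\lambda_n\phi_n$. Let $v_n$ and $f_n$ be the coordinates of $v(t)$ and $f(t)$. On $\Xi_t$ we have $f_n=(2\nu\lambda_n-\beta)v_n$ for some random $\beta$. So the polynomials
\[p_{in}(v)=f_iv_n-f_nv_i-2\nu(\lambda_i-\lambda_n)v_iv_n\]
all vanish there.

For a step function $h$, the variable $p_{in}(v(t))$ is $C^1$ along the lines $W+\varepsilon\int h$. Its simple zeros on each line are countable. The conditional measures on these lines are Gaussian. So almost surely its derivative $\ip{\nabla p_{in}}{\cA_th}$ vanishes on $\Xi_t$. Using a countable dense set of $h$, we see that almost surely on $\Xi_t$ all the vectors
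\[\nabla p_{in}=(2\nu\lambda_n-\beta)v_i\phi_n-(2\nu\lambda_i-\beta)v_n\phi_i\]
belong to $\cN_t$. Choosing $i$ with $v_i\ne0$, we find that they span an infinite dimensional space. This contradicts \eqref{dim}, so $\PP(\Xi_t)=0$. By Fubini's theorem, almost surely $\Xi_t$ occurs only for a null set of times $t$.

\emph{Step 3.} Suppose that $v\not\equiv0$ on $[0,T]$ and that $J_{0,T}^*\varphi\ne0$ for some $\varphi\in\cN_T$. Then $U$ never vanishes on $[0,T]$. By Step 1, on some open interval we have $v\ne0$ and $U=cSv=cSw$, where $c\ne0$ is locally in $W^{1,2}$. For smooth $\xi$, the identities \eqref{adj} and \eqref{polar} give
\[\tfrac d{dr}\ip U\xi=c\,\ip{S\xi}{-\nu\Delta v+\tfrac12\tB(w,w)}.\]
The equation for $v$ gives
\[\tfrac d{dr}\ip U\xi=\dot c\,\ip{S\xi}{v}+c\,\ip{S\xi}{\nu\Delta v+\tfrac12\tB(w,w)+f}.\]
Hence $\Pi f+2\nu\Delta v=-(\dot c/c)v$ almost everywhere on that interval. By Step 2 this has probability zero.

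So almost surely either $P_{\cN_T}J_{0,T}=0$, or $v\equiv0$ on $[0,T]$. In the second case $w$ takes values in $E_1$, and solutions of the linearized equation satisfy
\[\tfrac d{dt}q(\xi)=-2\nu\sum_k(|k|^2-1)|\xi_k|^2\le-4\nu q(\xi).\]
Since $\frac12\|\Pi\xi\|^2\le q(\xi)\le\|\xi\|^2$ and $\cN_T\subset E_1^\perp$, we conclude that
\[\|P_{\cN_T}J_{0,T}\|\le\|\Pi J_{0,T}\|\le\sqrt2e^{-2\nu T}.\qedhere\]
\end{proof}

\end{document}
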